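\documentclass{amsart}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Remark}[equation]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\D}{\mathbb{D}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Spa}{\operatorname{Spa}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\DB}{\mathrm{DB}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\dR}{\mathrm{dR}}
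\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\eh}{\mathrm{\acute{e}h}}
\newcommand{\proet}{\mathrm{pro\acute{e}t}}
\newcommand{\hotimes}{\mathbin{\widehat{\otimes}}}
\newcommand{\uOm}{\underline{\Omega}}

\begin{document}
\title[The Hodge--Tate spectral sequence for proper morphisms]{The relative Hodge--Tate spectral sequence\\ for arbitrary proper morphisms of rigid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every proper morphism of rigid spaces over a non-archimedean extension of $\Q_p$, we construct a relative Hodge--Tate spectral sequence and show that it degenerates. The morphism need not be smooth or flat, and the spaces need not be reduced. This extends both Heuer's theorem for smooth morphisms of reduced spaces and Guo's theorem for a single singular space. The $E_2$-terms are v-sheaves which interpolate the Du Bois cohomology of the fibres. They are computed by logarithmic forms without residues on semistable hypercovers.
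\end{abstract}
\maketitle

\section{Introduction}

\subsection{The relative Hodge--Tate sequence of a proper morphism}
Let $C$ be a complete algebraically closed extension of $\Q_p$. Every proper rigid space $X$ over $C$ has a degenerate Hodge--Tate spectral sequence
\begin{equation}\label{eq:abs}
E_2^{ij}=H^i(X_{\eh},\Omega^j_{\eh})(-j)\Rightarrow H^{i+j}_{\et}(X,\Q_p)\otimes_{\Q_p}C.
\end{equation}
For smooth $X$, the left hand side is Hodge cohomology, and the result is due to Scholze \cite{Sch13} and Bhatt--Morrow--Scholze \cite{BMS}. The general case is due to Guo \cite{Guo}, whose \'eh-cohomology is the rigid analogue of Du Bois cohomology.

Heuer \cite[Theorem 1.2, Corollary 5.12]{Heu} has put \eqref{eq:abs} into families. For a smooth proper morphism of reduced rigid spaces over a perfectoid field, he obtains a degenerate spectral sequence of vector bundles on the pro-\'etale site and on the v-site of the base. We show that properness is the only hypothesis needed for a result of this kind.

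\begin{Theorem}[Theorem \ref{t:main}]\label{t:intro}
Let $K$ be any non-archimedean field over $\Q_p$ and let $f\colon X\to S$ be any proper morphism of rigid spaces over $K$.
\begin{enumerate}
\item On the v-site $S_v$ there is a natural spectral sequence of $\O$-modules
\[E_2^{ij}=R^if_*\uOm^j_{X|S}(-j)\Rightarrow (R^{i+j}f_{v*}\Z_p)\hotimes\O.\]
It commutes with arbitrary base change. At a geometric point $s$ of $S$, it is the sequence \eqref{eq:abs} of the fibre $X_s$.
\item After a cover of $S$, each $R^if_*\uOm^j_{X|S}$ is a successive extension of sheaves of the form $E\otimes(\I_{Z'}/\I_Z)$. Here $Z'\subseteq Z$ are Zariski closed, $\I_Z\subseteq\I_{Z'}$ are their ideal sheaves in the v-topology, and $E$ is an analytic vector bundle on $Z$.
\item The spectral sequence degenerates at $E_2$.
\item If $f$ is smooth, then $R^if_*\uOm^j_{X|S}$ is the pullback of the analytic vector bundle $R^if_*\Omega^j_{X|S}$, and the sequence is already defined on $S_{\proet}$.
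\end{enumerate}
\end{Theorem}

The $E_2$-terms are given by differential forms. After a cover of $S$, we choose a hypercover $Y_\bullet$ of $X$ by affinoids which are semistable over closed subspaces of $S$. For a perfectoid space $T\to S$, let $\uOm^j(Y_{\bullet,T})$ consist of the relative logarithmic $j$-forms that have no residues in any fibre. Then $R^if_*\uOm^j_{X|S}$ is the sheaf associated to $T\mapsto H^i(\uOm^j(Y_{\bullet,T}))$. Its independence of $Y_\bullet$ is part of the theorem. Already for a degenerating elliptic curve, these sheaves do not come from coherent sheaves on $S$; see \S\ref{s:curves}.

Part (4) removes the reducedness assumption from Heuer's theorem. It rests on the following statement, whose local freeness assertion appears as a hypothesis in \cite[Remark 5.11]{Heu}.

\begin{Theorem}[Theorem \ref{t:deligne}]
Let $f\colon X\to S$ be a smooth proper morphism of rigid spaces over $K$, with $S$ not necessarily reduced. Then every $R^if_*\Omega^j_{X|S}$ is finite locally free and commutes with base change, and the relative Hodge--de Rham spectral sequence degenerates.
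\end{Theorem}

\subsection{Previous results}
The relative Hodge--Tate sequences known to us concern smooth or logarithmically smooth morphisms.
\begin{enumerate}
\item Families defined over a discretely valued field were treated by Hyodo \cite{Hyo}, Caraiani--Scholze \cite{CS} and Abbes--Gros \cite{AG}. In this setting, Diao--Lan--Liu--Zhu \cite{DLLZ} study the extension of de Rham local systems across a normal crossings boundary.
\item Gaisin--Koshikawa \cite{GK} treat morphisms with a smooth formal model.
\item The closest result is Heuer's. Gerth \cite{Ger} has given a version of it with coefficients in rigid analytic groups.
\end{enumerate}
For complex varieties, Kov\'acs \cite{Kov} defined relative Du Bois complexes with coherent cohomology; see \cite{Dir,KN} for recent developments. The passage from absolute to relative forms in \S\ref{s:finite} follows his idea.

\subsection{Degeneration}
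In the smooth case, the differentials are maps of vector bundles, so their vanishing can be tested on fibres. This test is not available for general v-sheaves. For example, let $\I$ be the v-sheaf of functions on a disc which vanish at the origin $t=0$. Then $\I/t\I$ is non-zero, although all of its fibres vanish.

Our main task is to show that such sheaves do not occur in $E_2$. We reduce this to the local freeness of logarithmic Hodge cohomology (Theorem \ref{t:free}), an analogue of a theorem of Steenbrink \cite{Ste}. Local freeness can be tested on small discs. There, the spreading out argument of Conrad--Gabber \cite[\S13]{BMS} brings us to a discretely valued field. Tate's computation of Galois cohomology \cite{Tat} then embeds logarithmic Hodge cohomology into a module built from \'etale cohomology, which is torsion-free.

For singular $f$, we make no assertion about the site $S_\proet$. We also do not discuss splittings of the Hodge--Tate filtration.

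\subsection{Semistable hypercovers}
The semistable reduction theorems of \cite{ALT,ATW} concern schemes, while the fibres of $f$ need not be algebraic. We only need a version that is local on the source. We deduce it from \cite{ALT} in \S\ref{s:hyper}, by combining Jung's method of resolution with Weierstrass preparation in the style of Denef--van den Dries \cite{DD}.

\section{Setup and recollections}
Rigid spaces are adic spaces locally of topologically finite type over $\Spa(K,\O_K)$. A geometric point is a morphism from $\Spa(C,\O_C)$, for any complete algebraically closed extension $C$ of $K$. We write $\lambda\colon S_v\to S_\an$ for the natural morphism of ringed sites, and $\B^d$ for the closed unit polydisc. We freely use resolution of singularities \cite{Tem}.

A morphism of qcqs rigid spaces is surjective, and hence a v-cover, as soon as its image contains the classical points of a dense Zariski open subset. Indeed, these points are dense in the constructible topology, cf.\ \cite[\S4]{Hub93}.

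\subsection{Zariski closed subspaces}
Let $S$ be affinoid, $Z\subseteq S$ Zariski closed and $T\to S$ affinoid perfectoid. The fibre product of diamonds $Z_T$ is affinoid perfectoid, and $\O^+(T)\to\O^+(Z_T)$ is almost surjective \cite[Theorem 7.4, Remark 7.5]{BS}. We put $\I_Z(T)=\ker(\O(T)\to\O(Z_T))$. Since finite Zariski closed covers are v-covers, we obtain:

\begin{Lemma}\label{l:extend}
Let $Z_1,Z_2$ be Zariski closed in an affinoid perfectoid space $T$. A function on $Z_1$ that vanishes on $Z_1\cap Z_2$ extends to a function on $T$ that vanishes on $Z_2$.\qed
\end{Lemma}

\begin{Definition}
A presheaf on affinoid perfectoid spaces over $S$ is \emph{detected by points} if a section which vanishes at all geometric points is zero. It is \emph{stratified} if there are closed subspaces $S=Z_0\supseteq\dots\supseteq Z_m=\emptyset$, finite projective $\O(Z_k)$-modules $E_k$, and a filtration by subpresheaves with graded pieces
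\[T\mapsto E_k\otimes_{\O(Z_k)}\ker\big(\O(Z_{k,T})\to\O(Z_{k+1,T})\big).\]
\end{Definition}
A stratified presheaf is detected by points. It is also a sheaf, because its graded pieces have exact augmented \v Cech complexes for all affinoid perfectoid v-covers.

\subsection{The \'eh- and h-topologies}
Guo's \'eh-topology is generated by \'etale covers, universal homeomorphisms and the maps $\mathrm{Bl}_Z X\sqcup Z\to X$. We write
\[\DB^j(X):=R\Gamma(X_\eh,\Omega^j_\eh).\]
This functor has Mayer--Vietoris sequences for finite closed covers and for projective morphisms which are isomorphisms outside a closed subspace.

\begin{Theorem}[Guo \cite{Guo}]\label{t:guo}
If $X$ is smooth, then $\DB^j(X)=R\Gamma(X,\Omega^j_X)$. For qcqs $X$ over $C$, the complex $R\Gamma_v(X,\O)$ has a functorial increasing filtration with graded pieces $\DB^j(X)(-j)[-j]$ for $j\ge0$. For smooth affinoid $X$, this recovers Scholze's isomorphism $H^j_v(X,\O)=\Omega^j(X)(-j)$. For proper $X$, the resulting spectral sequence \eqref{eq:abs} degenerates and is concentrated in degrees $0\le i,j\le\dim X$.
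\end{Theorem}

The \emph{h-topology} on qcqs rigid spaces is generated by \'eh-covers and finite surjections. By flattening \cite{RG} and Noetherian induction, projective surjections are h-covers.

A \emph{local alteration} is a finite composition of \'etale surjections of qcqs spaces and of analytified projective alterations of schemes $\Spec(A_\red)$ with $A$ affinoid. Local alterations preserve the dimension and pull back dense Zariski open subsets to dense ones. Every h-cover is refined by a local alteration with affinoid source.

\subsection{The Primitive Comparison Theorem}
For a Zariski-constructible $\Z_p$-sheaf $\mathbb G$, we put $\mathbb G\hotimes\O:=(\varprojlim_k\mathbb G/p^k\otimes\O^+/p^k)[\frac1p]$ on the v-site.

\begin{Proposition}\label{p:PCT}
Let $f\colon X\to S$ be proper and let $\mathbb G$ be a $p$-torsion-free Zariski-constructible $\Z_p$-sheaf on $X$. Then $R^nf_{v*}\mathbb G$ is Zariski-constructible, and
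\[R^nf_{v*}(\mathbb G\hotimes\O)=(R^nf_{v*}\mathbb G)\hotimes\O.\]
\end{Proposition}
\begin{proof}
The first assertion is due to Bhatt--Hansen \cite[\S3]{BH}. It implies that these sheaves have bounded torsion locally on $S$. So the system $R^nf_{v*}(\mathbb G/p^k)$ is pro-isomorphic to the surjective system $(R^nf_{v*}\mathbb G)/p^k$. By \cite[Theorem 5.2.7]{ALM}, which extends Scholze's theorem, the map
\[R^nf_{v*}(\mathbb G/p^k)\otimes\O^+/p^k\to R^nf_{v*}(\mathbb G/p^k\otimes\O^+/p^k)\]
is an almost isomorphism. We can pass to the limit since the v-topos is replete.
\end{proof}
The case of a closed immersion $Z\to S$ with open complement $u$ shows that $u_!\Z_p\hotimes\O=\I_Z$. In the same way, $u_!(\O^+/p)$ is almost acyclic on affinoid perfectoid spaces.

\section{Differential forms on semistable charts}
As in \cite{Heu}, a morphism of affinoids is standard-\'etale if it is a composition of rational localisations and finite \'etale maps.

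\begin{Definition}
A \emph{chart} over an affinoid $Z$ is an affinoid $W$ with a standard-\'etale map to
\[V=\Big\{\prod_{a\in\Sigma_k}x_a=t_k\ \text{ for }k=1,\dots,m\Big\}\subseteq\B^\Sigma_Z.\]
Here $\Sigma=\Sigma_1\sqcup\dots\sqcup\Sigma_m$ is a finite set divided into non-empty blocks, and $t_k\in\O^+(Z)$. An affinoid over $S$ is \emph{piecewise semistable} if it is a finite disjoint union of charts over closed subspaces $Z\subseteq S$. An affinoid perfectoid $T\to S$ is \emph{adapted} to it if $T$ lives over $\Q_p(\mu_{p^\infty})$ and each $t_k$ has a compatible system of $p$-power roots on the corresponding $Z_T$.
\end{Definition}
A torus is the case $x_0x_1=1$, and a disc is a rational subspace of a torus. So factors of both kinds are allowed in $V$. The adapted $T$ form a basis of $S_v$ which contains all geometric points.

Let $\Lambda$ be the $\Q_p$-vector space with generators $d\log x_a$ and relations $\sum_{a\in\Sigma_k}d\log x_a=0$. The relative logarithmic $j$-forms on $W$ are $\Omega^j_{\log}(W)=\O(W)\otimes\wedge^j\Lambda$, and likewise after base change. For $F\subseteq\Sigma$, let $W_F=\{x_a=0\text{ for }a\in F\}$, and let $\Lambda_F\subseteq\Lambda$ be spanned by the $d\log x_a$ with $a\notin F$.

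\begin{Definition}
For adapted $T$, let $\uOm^j(W_T)\subseteq\Omega^j_{\log}(W_T)$ be the submodule of forms whose value at every geometric point of every $W_{F,T}$ lies in $C\otimes\wedge^j\Lambda_F$.
\end{Definition}

The following computation uses the Kummer tower, as in \cite{DLLZ}. Over the singular locus this tower is not a torsor, and that is the source of the residue condition.

\begin{Proposition}\label{p:local}
Let $W$ be a chart and let $T$ be adapted. Then $W_T$ is sousperfectoid, and there is a unique isomorphism
\[H^j_v(W_T,\O)=\uOm^j(W_T)(-j)\]
which is compatible with Scholze's isomorphism on the smooth loci of the geometric fibres.
\end{Proposition}
\begin{proof}
Replacing $T$ by $Z_T$, we may assume that $Z=S$. Let $V_\infty\to V_T$ be obtained by adjoining compatible $p$-power roots of the $x_a$, subject to $\prod_{a\in\Sigma_k}x_a^{1/p^n}=t_k^{1/p^n}$. The monomials $x^e$, where $e\in\N[\frac1p]^\Sigma$ has a zero entry in each block, form an orthonormal basis of $\O(V_\infty)$ over $\O(T)$. This shows that $V_\infty$ is affinoid perfectoid. Hence so is $W_\infty=W\times_VV_\infty$. The group
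\[\Gamma=\Big\{\gamma\in\Z_p(1)^\Sigma:\ \sum_{a\in\Sigma_k}\gamma_a=0\text{ for all }k\Big\}\]
acts transitively on the geometric fibres of the v-cover $W_\infty\to W_T$. A point at which exactly the $x_a$ with $a\in F$ vanish has stabiliser $\Gamma_F=\Gamma\cap\Z_p(1)^F$. The quotient $\Gamma/\Gamma_F$ is finite free over $\Z_p$, and $\operatorname{Hom}(\Gamma/\Gamma_F,\Q_p(1))=\Lambda_F$.

Put $B=\O(W_T)$ and $B_\infty=\O(W_\infty)$, and choose a basis $g_1,\dots,g_d$ of $\Gamma$. Sort the monomials according to the first $g_l$ that moves them. After base change from $V$ to $W$, this gives a decomposition of Banach $B$-modules with $\Gamma$-action
\begin{equation}\label{eq:decomp}
B_\infty=B\oplus B_1\oplus\dots\oplus B_d
\end{equation}
such that $g_l-1$ has a continuous inverse on $B_l$. In particular, $B$ is sousperfectoid. The ideal $I_F\subseteq B_\infty$ of functions vanishing over $W_F$ is the closed $B$-span of the monomials involving some $x_a$ with $a\in F$. The projections in \eqref{eq:decomp} and the inverses of the $g_l-1$ are continuous, $B$-linear, and multiply each monomial by a scalar. They therefore preserve $I_F$.

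The terms of the \v Cech nerve of $W_\infty\to W_T$ are Zariski closed in powers of $W_\infty$ over $T$, so they are affinoid perfectoid. The $n$-th term is v-covered by $W_\infty\times\Gamma^n$. Thus $R\Gamma_v(W_T,\O)$ is computed by the following complex of continuous cochains:
\[\mathcal C^n=\{c\colon\Gamma^n\to B_\infty\mid c\bmod I_F\text{ factors through }(\Gamma/\Gamma_F)^n\text{ for all }F\}.\]
Sending $b\otimes\ell_1\wedge\dots\wedge\ell_j$ to the cocycle $(\gamma_1,\dots,\gamma_j)\mapsto\frac{b}{j!}\det(\ell_k(\gamma_l))$ defines a map
\begin{equation}\label{eq:qis}
\textstyle\bigoplus_j\uOm^j(W_T)(-j)[-j]\to\mathcal C^\bullet.
\end{equation}

List the subsets $F_1,F_2,\dots$ of $\Sigma$ by decreasing size. Filter both sides of \eqref{eq:qis} by the condition of vanishing over $W_{F_1}\cup\dots\cup W_{F_{q-1}}$. For $F=F_q$, put
\[\mathfrak a=\textstyle\bigcap_{a\notin F}I_{\{a\}},\qquad N_\infty=\mathfrak a/(\mathfrak a\cap I_F).\]
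By Lemma \ref{l:extend}, $N_\infty$ consists of the functions on $W_{F,\infty}$ which vanish over $W_{F'}$ for all $F'\supsetneq F$. It inherits a decomposition $N\oplus N_1\oplus\dots\oplus N_d$ from \eqref{eq:decomp}. The $q$-th graded piece of \eqref{eq:qis} is
\[\textstyle\bigoplus_jN\otimes\wedge^j\Lambda_F(-j)[-j]\to C^\bullet_{\mathrm{cts}}(\Gamma/\Gamma_F,N_\infty).\]
Indeed, the graded pieces clearly inject into these terms. Conversely, lift a cochain of $\Gamma/\Gamma_F$ to one with values in $\mathfrak a$. The lift vanishes modulo $I_{F'}$ if $F'\not\subseteq F$, and otherwise $\Gamma_{F'}\subseteq\Gamma_F$. So it lies in the $q$-th step of $\mathcal C^\bullet$. Forms are lifted in the same way, to $(\mathfrak a\cap B)\otimes\wedge^j\Lambda_F$.

The displayed map is a quasi-isomorphism, because $\Gamma/\Gamma_F$ acts trivially on $N$ and $g_l-1$ is invertible on $N_l$. Hence \eqref{eq:qis} is one. It sends $d\log x_a$ to the Kummer class of $x_a$ and wedge products to cup products, as does Scholze's isomorphism \cite[Proposition 3.23, Lemma 3.24]{Sch13}. Uniqueness holds because $B$ is uniform and the smooth locus is dense in each fibre.
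\end{proof}

In particular, $Y\mapsto\uOm^j(Y_T)$ is functorial for all $S$-morphisms between piecewise semistable affinoids. The irreducible components of the geometric fibres are smooth, and on them this functoriality is the usual pullback of forms. This characterises it.

\section{Semistable hypercovers}\label{s:hyper}
Let $S=\Spa(A)$ be affinoid. An \emph{overconvergent affinoid} over $S$ is a closed subspace of some $\B^d_S$, together with the germ of an extension to polydiscs of radius $>1$. Functions and morphisms are called overconvergent if they extend to the germ.

Overconvergent affinoids are stable under base change, fibre products, rational localisation, and finite covers defined on the germ. An overconvergent morphism $Y\to Y'$ makes $Y$ an overconvergent affinoid over $Y'$, via its graph. A coherent sheaf on the germ which vanishes on the affinoid is zero, so divisibility of overconvergent functions can be tested on the affinoid. If $X\to S$ is proper, then by Kiehl's definition $X$ is, locally on $S$, a finite union of overconvergent affinoid open subspaces.

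\begin{Definition}
Let $X\to S$ be proper. A \emph{hypercover of length $N$} is an $N$-truncated h-hypercover $Y_\bullet\to X$ made of overconvergent affinoids and overconvergent morphisms. It is \emph{semistable} if $Y_0,\dots,Y_N$ are piecewise semistable over $S$.
\end{Definition}
Both notions are stable under base change and extension of $K$. When we need a full simplicial object, we take the coskeleton. The goal of this section is:

\begin{Theorem}\label{t:hyper}
Let $X\to S$ be proper and $N\in\N$. After a local alteration of $S$, there is a semistable hypercover of length $N$. It can be chosen to refine any given hypercover of length $N$.
\end{Theorem}

\subsection{Local algebraisation}
We call an $S$-morphism \emph{generically surjective} if its image contains all classical points over a dense Zariski open subset of $S$.

\begin{Proposition}\label{p:alg}
Let $X$ be an overconvergent affinoid over $S$ and let $G$ be a finite set of overconvergent functions on $X$. After a local alteration of $S$, there are a separated $A$-scheme $\V$ of finite type, an overconvergent affinoid $Y$, and overconvergent $S$-morphisms
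\[\V^\an\leftarrow Y\to X\]
of which the first is \'etale and the second is generically surjective. Moreover, each $g\in G$ is on $Y$ the product of a unit and a function on $\V$.
\end{Proposition}
\begin{proof}
Solutions pull back along local alterations. So we may make local alterations at any time, treat the components of $S$ separately, and solve finitely many such problems at once. We may also replace $\V$ by a proper or \'etale cover $\V'$, since finitely many overconvergent affinoids in $Y\times_\V\V'$ cover $Y$.

Assume that $A$ is a domain and that the germ of $X$ is finite over that of $\B^d_S$. We use induction on $d$. Choose an overconvergent function $\Delta\neq0$ on $\B^d_S$ such that $X_\red$ is \'etale over $\{\Delta\ne0\}$, and each $g\in G$ is zero or invertible on each connected component of this \'etale cover.

\emph{Step 1: Weierstrass preparation, for $d>0$.} After blowing up the ideal of coefficients of $\Delta$ and localising, we have $\Delta=a\Delta_1$, where $a\in A$ is a non-zero-divisor and $\Delta_1$ is non-zero on every fibre. Let $s$ be a rank one point of $S$. For a general polyradius $\rho$ with entries in $|\overline K^\times|$ slightly larger than $1$, a single term of $\Delta_1(s)$ is dominant at $\rho$. The same term is dominant at $(1+\epsilon)\rho$ for small $\epsilon$. Both conditions persist on a neighbourhood of $s$ in the Berkovich space.

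We pass to a finite affinoid cover of $S$ and a finite extension of $K$, enlarge $X$ to polyradius $\rho$, and rescale the coordinates. A solution for the larger space restricts to one for $X$. Up to a unit of $A$, the reduction of $\Delta_1$ is now a monomial, both on the unit polydisc and on a larger one. The substitution $x_i\mapsto x_i+x_d$ for $i<d$ makes this monomial monic in $x_d$. By Weierstrass preparation, $\Delta=auP$ on the germ, where $u$ is a unit and $P$ is a Weierstrass polynomial in $x_d$. Multiplying $\Delta$ by $x_d$, we may assume that $\deg P\ge1$.

The part of $X$ over $\{P=0\}$ is finite over $\B^{d-1}_S$, so it has a solution by induction. The part over $\{a=0\}$ can be ignored, as can the part over $\{\Delta=0\}$ when $d=0$. It remains to cover the part over $\{\Delta\neq0\}$.

\emph{Step 2: Making the zero locus of $\Delta$ algebraic.} We construct a generically surjective map $Y_1\to\B^d_S$, with $Y_1$ \'etale over some $\V_1^\an$, such that the zero set of $\Delta$ on $Y_1$ comes from $\V_1$. For $d=0$, take $Y_1=S$.

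For $d>0$, choose a finite free cover $X'\to\B^{d-1}_S$ over which $P=\prod_l(x_d-r_l)$. Let $\V^\an\leftarrow Y'\to X'$ be a solution for the functions $r_k-r_l$. Thus $r_k-r_l=u_{kl}b_{kl}$ with units $u_{kl}$ and $b_{kl}\in\O(\V)$. For each $k$, consider
\[Y_{1,k}=\{x_d-r_k=w_l(x_d-r_l)\text{ for all }l\ne k\}\subseteq Y'\times\B^1\times\B^{\deg P-1}.\]
These spaces cover $Y'\times\B^1$: given a point, choose $k$ such that $r_k$ is a root nearest to $x_d$. With $y=x_d-r_k$ and $[\alpha_l:\beta_l]=[u_{kl}w_l:1-w_l]$, the equations become $\beta_ly=\alpha_lb_{kl}$. So $Y_{1,k}$ is \'etale over the subscheme of $\V\times\mathbb A^1\times(\mathbb P^1)^{\deg P-1}$ with these equations. The zero set of $\Delta$ on $Y_{1,k}$ is $\{ay=0\}$. We take $Y_1=\bigsqcup_kY_{1,k}$.

\emph{Step 3: Removing the ramification.} Resolve $\V_1$, localise, and discard the components over which $\Delta=0$. Then $\V_1$ is regular, and the zero set of $\Delta$ comes from a strict normal crossings divisor $s_1\cdots s_e=0$. Let $\V_2$ be obtained by adjoining $m$-th roots of the $s_i$, for sufficiently divisible $m$. Let $Y_2$ be the normalisation of $Y_1\times_{\V_1}\V_2$ in the pullback of the \'etale cover $X_\red|_{\Delta\neq0}$. We form it on the germ, so it is overconvergent.

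By Abhyankar's lemma, $Y_2$ is \'etale over $\V_2^\an$. It generically covers $X|_{\Delta\ne0}$. On each component of $Y_2$, a function $g\in G$ is zero or has its divisor in $s_1\cdots s_e=0$. In the second case it is locally a unit times a monomial in the $s_i^{1/m}$. We pass to a finite rational cover of $Y_2$, with one copy of $\V_2$ for each member.
\end{proof}

\begin{Corollary}\label{c:generic}
Let $X$ be an overconvergent affinoid over $S$. After a local alteration of $S$, there is a generically surjective overconvergent map $Y\to X$ from a finite disjoint union of charts over $S$.
\end{Corollary}
\begin{proof}
Apply Proposition \ref{p:alg}. We compactify $\V$, and treat its irreducible components which dominate a component of $\Spec A$ one at a time. By the main theorem of \cite{ALT}, after a projective alteration of $\Spec A$ the proper transform of such a component has a projective modification $\V'$ which is semistable over $\Spec A$. So, \'etale-locally on source and target, $\V'$ is \'etale over a product of an affine space and schemes $\prod_ax_a=t_k$. As $\V'$ is proper, all $t_k$ lie in $A$ after an \'etale cover of $\Spec A$.

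Pull this back to $Y$ and rescale the coordinates by powers of $p$. We conclude since \'etale maps are locally standard-\'etale \cite[Lemma 2.2.8]{Hub96}.
\end{proof}

\begin{Corollary}\label{c:hcover}
An overconvergent affinoid $X\to S$ which surjects onto $S$ is an h-cover.
\end{Corollary}
\begin{proof}
Take $Y$ as in Corollary \ref{c:generic}. Then $Y\to S$ is generically surjective, hence surjective. Any $(C,C^+)$-point of a chart can be moved into the smooth locus of its fibre: in each block, replace all but one of the vanishing coordinates by small non-zero values. So the smooth locus of $Y\to S$ still surjects onto $S$. It therefore has a section after an \'etale cover.
\end{proof}

\subsection{Extending covers from closed subspaces}
\begin{Lemma}\label{l:retract}
Let $Z\subseteq S$ be Zariski closed and let $Z'\to Z$ be an h-cover. Then there is a local alteration $S'\to S$ such that $(Z\times_SS')_\red\to Z$ factors through $Z'$.
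\end{Lemma}
\begin{proof}
Assume $Z\ne\emptyset$. It suffices to find an h-cover $q\colon S_2\to S$ and a morphism $r\colon S_2\to Z$ which agrees with $q$ on $q^{-1}(Z)_\red$. We can then refine $S_2\times_{r,Z}Z'\to S$ by a local alteration.

Embed $S$ in $\B^n$. For each irreducible component $Z_\alpha$ of $Z_\red$, Noether normalisation gives a map $\B^n\to\B^{d_\alpha}$ which is finite and surjective on $Z_\alpha$. Let $\widetilde Z_\alpha\to Z_\alpha$ be the normalisation in a Galois closure over $\B^{d_\alpha}$. Let $q\colon S_1\to S$ be the fibre product of the finite covers $S\times_{\B^{d_\alpha}}\widetilde Z_\alpha$. The Galois conjugates of the maps $S_1\to\widetilde Z_\alpha\to Z$ are finitely many morphisms $r_l\colon S_1\to Z$. The Galois groups act transitively on geometric fibres, so at every geometric point of $q^{-1}(Z)$ some $r_l$ agrees with $q$.

Let $S_{2,k}\to S_1$ parametrise $n\times n$-matrices $M_l$ with entries in $\B^1$ such that $q-r_k=M_l(q-r_l)$ for all $l$. At each point of $S_1$ we can choose $k$ which minimises the norm of $q-r_k$. So $S_2=\bigsqcup_kS_{2,k}$ surjects onto $S_1$, and is an h-cover by Corollary \ref{c:hcover}. Put $r=r_k$ on $S_{2,k}$.
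\end{proof}

\begin{proof}[Proof of Theorem \ref{t:hyper}]
We claim that, after a local alteration of $S$, every overconvergent affinoid $M$ receives a surjective overconvergent map from a piecewise semistable one. Corollary \ref{c:generic} covers $M$ outside the preimage of a nowhere dense closed $Z\subseteq S$. By induction on $\dim S$, the claim holds for $M_Z$ after a local alteration $Z'\to Z$. By Lemma \ref{l:retract}, this solution pulls back to one over a closed subspace of a local alteration of $S$. This proves the claim.

By Corollary \ref{c:hcover}, applied over the base $M$, the surjection is an h-cover. The usual inductive construction of split hypercovers and their refinements \cite[\S6.2]{Del74} now applies. It needs $N+1$ applications of the claim.
\end{proof}

\section{Cohomology and base change for logarithmic forms}

\subsection{Descent for the h-topology}
We first prove the rigid analogue of the h-descent of differential forms \cite{HJ}. For closed $E\subseteq Y$, let $\DB^j(Y,E)$ be the fibre of $\DB^j(Y)\to\DB^j(E)$.

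\begin{Lemma}\label{l:toric}
Suppose that $Y$ is locally smooth over the analytification of a normal toric variety, with $E$ the preimage of the reduced toric boundary. Then $\DB^j(Y,E)=R\Gamma(Y,I_E\Omega^j_Y(\log E))$.
\end{Lemma}
\begin{proof}
Suppose first that $E=\bigcup E_a$ is a strict normal crossings divisor in a smooth space. Then this follows from Theorem \ref{t:guo}, Mayer--Vietoris and the exact sequence
\[\textstyle 0\to I_E\Omega^j_Y(\log E)\to\Omega^j_Y\to\bigoplus_a\Omega^j_{E_a}\to\bigoplus_{a<b}\Omega^j_{E_a\cap E_b}\to\cdots.\]
In general, we work locally and take a projective toric resolution $\pi\colon(Y',E')\to(Y,E)$. This does not change the left hand side. It does not change the right hand side either, because $\pi^*\Omega^j_Y(\log E)=\Omega^j_{Y'}(\log E')$ and $R\pi_*I_{E'}=I_E$, cf.\ \cite{Dan}. The local identifications are determined on $Y\setminus E$, so they glue.
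\end{proof}

\begin{Proposition}\label{p:hdescent}
The functor $\DB^j$ satisfies descent for h-hypercovers.
\end{Proposition}
\begin{proof}
As $\DB^j$ lives in degrees $\ge0$, it suffices to prove \v Cech descent for a finite surjection $X'\to X$ of affinoids. We use induction on $\dim X$. For $M\to X$, let $Q(M)$ be the cone of the descent map for $X'\times_XM\to M$. Then $Q$ satisfies \'eh-descent and vanishes if $\dim M<\dim X$. By resolution, Abhyankar's lemma and \'etale descent, we may therefore assume the following. The space $X$ is smooth, $D=\{s_1\cdots s_e=0\}$ is a strict normal crossings divisor, and over $X\setminus D$ the cover $X'_\red$ is \'etale and split by the Kummer cover $X''=X[s_i^{1/m}]$ with Galois group $G$.

Since $Q(D)=0$, we may replace $\DB^j(M)$ by $\DB^j(M,M_D)$. For a term $M$ of the \v Cech nerve, this is unchanged when we pass to the normalisation of the closure of $(M\setminus M_D)_\red$. That normalisation is a disjoint union of quotients $X''/H$, and corresponds to a finite $G$-set $\Xi$. By Lemma \ref{l:toric}, we obtain $\operatorname{Hom}_G(\Q[\Xi],\DB^j(X'',X''_D))$. The \v Cech nerve of a non-empty $G$-set gives a resolution of $\Q$, and $\Q[G]$ is semisimple. Hence $Q(X)=0$.
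\end{proof}

\subsection{Finiteness}\label{s:finite}
For the rest of this section, $S=\Spa(A)$ is smooth and connected of dimension $r$, and $D\subseteq S$ is a strict normal crossings divisor. We only consider piecewise semistable affinoids which are \emph{compatible with $D$}. This means that each chart either lies over $D$, or is a chart over $S$ in which each $t_k$ is zero or invertible outside $D$.

We call a chart over $S$ \emph{non-degenerate} if no $t_k$ is zero. Such a chart $W$, with $E=W_D$, is as in Lemma \ref{l:toric}, and $I_E=I_D\O_W$. Any $S$-morphism of non-degenerate charts respects these boundaries. It therefore pulls back absolute and relative logarithmic forms.

A general chart $W$ over $S$ is the union of the $W_F$, where $F$ consists of one element from each block with $t_k=0$. These spaces and all their intersections are non-degenerate charts. Let $\check C(W,\Omega^j_{\log})$ be the alternating \v Cech complex of their relative logarithmic forms, and put
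\[\omega^j(W):=H^0(\check C(W,\Omega^j_{\log})).\]
For a chart over $D$, put $\omega^j(W)=0$. A connected non-degenerate chart is normal and flat over $S$. So any map from it to $W$ factors through some $W_F$, and it has no map to a chart over $D$. It follows that $\omega^j$ is a functor from piecewise semistable affinoids to Banach $A$-modules.

\begin{Lemma}\label{l:omega}
The complex $\check C(W,\Omega^j_{\log})$ is a resolution of $\omega^j(W)$. For piecewise semistable $Y$, the complex $\DB^j(Y,Y_D)$ is concentrated in degree $0$, and has a functorial filtration with graded pieces
\[I_D\Omega^a_S(\log D)\otimes_A\omega^{j-a}(Y),\qquad 0\le a\le j,\]
of which the one with $a=0$ is a quotient.
\end{Lemma}
\begin{proof}
By flatness, the first claim can be checked on the $A$-scheme given by the equations of $V$. There the complex is a direct sum indexed by monomial forms in the variables of the blocks with $t_k=0$. Such a form survives on $V_F$ if and only if it involves no variable from $F$. So each non-zero summand is the cochain complex of a simplex with constant coefficients.

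For non-degenerate charts, the second claim follows from Lemma \ref{l:toric} and the logarithmic cotangent sequence. The general case follows by Mayer--Vietoris and the first claim.
\end{proof}

\begin{Proposition}\label{p:finite}
Let $X\to S$ be proper with a semistable hypercover $Y_\bullet$ of length $N$.
\begin{enumerate}
\item The $A$-module $H^i(\omega^j(Y_\bullet))$ is finitely generated for $i+j<N$.
\item Let $X'\subseteq X$ be a closed subspace containing $X\setminus X_D$. Let $Y'_\bullet$ be a semistable hypercover of $X'$ of length $N$, with a map to $Y_\bullet$ over $X$. Then $H^i(\omega^j(Y_\bullet))\to H^i(\omega^j(Y'_\bullet))$ is bijective for $i+j<N-1$.
\end{enumerate}
\end{Proposition}
\begin{proof}
By Proposition \ref{p:hdescent}, the complex $\DB^j(Y_\bullet,Y_{\bullet,D})$ computes $\DB^j(X,X_D)$ in degrees $<N$. The latter has finitely generated cohomology, by Kiehl's theorem applied to proper \'eh-hypercovers with smooth terms. It is unchanged when $X$ is replaced by $X'$. Both claims follow from Lemma \ref{l:omega} by induction on $j$. Indeed, $H^i$ of the piece with $a=0$ lies in an exact sequence between $H^i$ of the whole complex and $H^{i+1}$ of the part with $a\ge1$.
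\end{proof}

\subsection{Base change}
For Banach $A$-modules $M$ and $M'$, put
\[M\hotimes^L_AM':=(M\hotimes_KM')\otimes^L_{A\hotimes_KA}A.\]
Since $S$ is smooth, this lives in degrees $[-r,0]$. It sends short exact sequences of Banach modules to exact triangles and commutes with $M\mapsto M\langle z\rangle$. Moreover $A\hotimes^L_AM'=M'$.

\begin{Lemma}\label{l:bc}
Let $Y$ be piecewise semistable.
\begin{enumerate}
\item Let $\D\to S$ be a map from a disc over an extension of $K$ whose image is not contained in $D$. Then $\omega^j(Y)\hotimes^L_A\O(\D)=\omega^j(Y_\D)$.
\item Let $T$ be adapted, let $J=\I_D(T)$, and write $\I$ for the ideal v-sheaf of the preimage of $D$. Then $\omega^j(Y)\hotimes^L_AJ=H^j_v(Y_T,\I)(j)$, and there is a functorial exact sequence
\[0\to\omega^j(Y)\hotimes^L_AJ\to\uOm^j(Y_T)\to\uOm^j(Y_{D_T})\to0.\]
\end{enumerate}
\end{Lemma}
\begin{proof}
Charts over $D$ contribute nothing, so let $Y=W$ be a chart over $S$. We first show that $\O(W)\hotimes^L_AR=\O(W_R)$ for $R=\O(\D)$, $\O(T)$ or $\O(D_T)$. This holds for $V$, whose algebra is topologically free over $A$. It passes to finite \'etale covers. A rational localisation is a composition of quotients of rings $B\langle z\rangle$ by elements $z-g$ or $1-gz$. For uniform $B$, multiplication by these is injective with closed image \cite[Lemma 2.8.8]{KL}. All rings involved are uniform before and after base change, so the claim follows.

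By Lemma \ref{l:omega}, this gives (1). Suppose that $W$ is non-degenerate. Then the residue conditions only concern points over $D$. So $\uOm^j(W_T)$ is the preimage of $\uOm^j(W_{D_T})$ under the surjection $\Omega^j_{\log}(W_T)\to\Omega^j_{\log}(W_{D_T})$. Together with Proposition \ref{p:local}, this proves (2) for $W$.

In general, $\omega^j(W)\hotimes^L_AJ$ is thus represented by the \v Cech complex of the groups $H^j_v(W_{F,T},\I)(j)$. It lives both in degrees $\le0$ and in degrees $\ge0$. Descent for the v-cover by the $W_F$ then identifies it with $H^j_v(W_T,\I)(j)$. In particular, this group is detected by the geometric points of $T$ outside $D$. The boundary map from $H^{j-1}_v(W_{D_T},\O)$ vanishes at such points, so it is zero. Functoriality in $Y$ can be checked at the same points, where it is that of Scholze's isomorphism.
\end{proof}

From now on we fix $n\in\N$. The notation $N\gg0$ means that $N$ exceeds a bound which depends only on $n$ and $\dim S$.

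\begin{Corollary}\label{c:perfect}
In Proposition \ref{p:finite}, let $N\gg0$. Then there are bounded complexes $P_j$ of finite projective $A$-modules such that, for $i+j\le n$ and all Banach $A$-modules $M$,
\[H^i(\omega^j(Y_\bullet)\hotimes^L_AM)=H^i(P_j\otimes_AM).\]
\end{Corollary}
\begin{proof}
Put $m=N-1-j$. As $A$ is regular, $\tau^{\le m}\omega^j(Y_\bullet)$ is represented by a bounded complex $P_j$ of finite projective modules. The cone of $P_j\to\omega^j(Y_\bullet)$ is a complex of Banach modules which is exact in degrees $\le m$. After applying $\hotimes_KM$ it is exact in degrees $<m$. So after applying $\hotimes^L_AM$ it is exact in degrees $<m-r$.
\end{proof}

\subsection{Local freeness}
We need the following variant of the Conrad--Gabber argument \cite[Proposition 13.15]{BMS}.

\begin{Lemma}\label{l:spread}
Let $X\to\D$ be flat and proper, where $\D$ is a disc over $C$ with coordinate $t$. After shrinking $\D$ around $0$, the family is the pullback of a proper morphism $\mathcal X\to\mathcal S$ along a map $\D\to\mathcal S$. Here $\mathcal S$ is affinoid over a complete discretely valued subfield $K_0\subseteq C$ with perfect residue field.
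\end{Lemma}
\begin{proof}
By formal flattening \cite{BL}, after shrinking and rescaling $\D$ there is a flat proper formal model $\mathfrak X$ over $\O_C\langle t\rangle$. Let $k$ be the residue field of $C$, and choose a lift $W(k)\to\O_C$. The fibre of $\mathfrak X$ over the $k$-point $t=0$ has a versal formal deformation over a complete Noetherian local $W(k)$-algebra $R$.

The rings $R_m=\O_C[t]/(p,t)^m$ are filtered unions of Artinian local $W(k)$-algebras with residue field $k$. Suppose given a map $R\to R_m$ and an identification of the induced deformation with $\mathfrak X_{R_m}$. By finite presentation, these data and $\mathfrak X_{R_{m+1}}$ descend to an Artinian subring of $R_{m+1}$ and its image in $R_m$. By versality, they lift to $R_{m+1}$. In the limit we obtain a map $R\to\O_C[[t]]\to\O_C\langle t/p\rangle$ which induces the pullback of $\mathfrak X$.

Let the $z_l$ generate the maximal ideal of $R$. For large $e$, the images of the $z_l^e$ are divisible by $p$. So the map factors through the $p$-adic completion of $R[w_l]/(pw_l-z_l^e)$, which is topologically of finite type over $W(k)$. Take generic fibres.
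\end{proof}

\begin{Theorem}\label{t:free}
Let $X\to S$ be proper with a semistable hypercover $Y_\bullet$ of length $N\gg0$. For $i+j\le n$, the $A$-module $\mathcal E^{ij}=H^i(\omega^j(Y_\bullet))$ is finite projective, and
\[H^i(\omega^j(Y_\bullet)\hotimes^L_AM)=\mathcal E^{ij}\otimes_AM\]
for all Banach $A$-modules $M$.
\end{Theorem}
\begin{proof}
\emph{Step 1: Reduction to discs.} For a disc $S=\D$ with $D=\{t=0\}$, consider the assertion
\begin{equation}\label{eq:tf}
H^i(\omega^j(Y_\bullet))\text{ has no $t$-torsion for }i+j\le n+1.
\end{equation}
By Lemma \ref{l:bc} and Corollary \ref{c:perfect}, it can be checked after any non-constant map of small pointed discs, and after extending $K$.

Assume \eqref{eq:tf} over all finite extensions of $K$, and let $S$ be general. Any classical point $s$ has a polydisc neighbourhood over $k(s)$. So there is a disc through $s$ whose other points avoid $D$ and lie in the dense open locus where all cohomology of $P_j$ is locally free. By \eqref{eq:tf} on this disc, $\dim H^i(P_j\otimes k(s))$ equals the generic value for $i+j\le n$. The theorem then follows from the usual argument for Grauert's theorem \cite[Lemma 3.17]{Heu}.

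\emph{Step 2: Proof of \eqref{eq:tf} when $K$ is discretely valued with perfect residue field.} Let $u\colon U\to\D$ be the punctured disc. After shrinking $\D$, the torsion-free quotients $\mathbb L^m$ of the $u^*R^mf_{v*}\Z_p$ are local systems. Finite \'etale covers of $U$ extend to finite covers of $\D$ \cite[Theorem 1.6]{Han}. So after a map of pointed discs, we may assume that all $\mathbb L^m/p$ are constant.

Each non-zero $t_k$ in a chart over $\D$ is a unit times some $t^{m_k}$. If $m_k=0$, the corresponding factor of $V$ is a rational subspace of a polydisc, and we replace it by tori. Now multiply $t$ by a small constant, so that $\D=\{|t|\le\epsilon\}$ with $\epsilon\le1$, and $|t^{m_k}/t_k|\le1$ whenever $m_k>0$. Absorbing these units into coordinates, we arrange that $t_k=t^{m_k}$.

Let $K_\infty$ be the completion of $K(\mu_{p^\infty})$. After a finite extension of $K$, this comes from a totally ramified $\Z_p$-extension, with generator $\gamma$. Let $T\to\D_{K_\infty}$ be obtained by adjoining $t^{1/p^\infty}$. Then $T$ is adapted, and $\gamma$ acts on $T$ over $\D$, fixing the roots of $t$. We have
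\[J=\I_D(T)=J_0\hotimes_KK_\infty,\qquad J_0=\widehat\bigoplus_{e\in\Z[1/p],\ 0<e\le1}A\,t^e.\]

We claim that $H^m_v(X_T,\I)$ has no $t$-torsion. By Proposition \ref{p:PCT}, $R^mf_{v*}\I=u_!\mathbb L^m\hotimes\O$. Each $u_!(\mathbb L^m/p^k)\otimes\O^+/p^k$ is a successive extension of copies of $u_!(\O^+/p)$, so it is almost acyclic on $T$. Hence $H^m_v(X_T,\I)=H^0(T,u_!\mathbb L^m\hotimes\O)$. This injects into the sections over $U_T$, where $t$ is invertible.

Now consider the $A[\gamma]$-linear descent spectral sequence of $Y_{\bullet,T}$ with coefficients in $\I$. The module $J$ is torsion-free, hence flat, over the principal ideal domain $A$. By Lemma \ref{l:bc} and Corollary \ref{c:perfect}, in a range of degrees that grows with $N$ the sequence reads
\[E_2^{ab}=H^a(\omega^b(Y_\bullet))\otimes_AJ(-b)\Rightarrow H^{a+b}_v(X_T,\I).\]
Twist it by $(j)$. By Tate \cite[\S3.1, Proposition 7]{Tat}, $\gamma-1$ has a continuous inverse on $K_\infty(l)$ for $l\ne0$, and on a $\gamma$-stable closed complement of $K$ in $K_\infty$. So each term is the sum of a part on which $\gamma-1$ is nilpotent and a part on which it is bijective. Modules with such a decomposition are closed under kernels, cokernels and extensions, and taking the nilpotent part is exact.

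The nilpotent part of $E_2$ is concentrated in the row $b=j$, where it is $H^a(\omega^j(Y_\bullet))\otimes_AJ_0$. This module therefore embeds in $H^{a+j}_v(X_T,\I)(j)$. As $A$ is a direct summand of $J_0$, we obtain \eqref{eq:tf}.

\emph{Step 3: Proof of \eqref{eq:tf} in general.} We may assume $K=C$. Let $X'\subseteq X$ be defined by the $t$-power torsion of $\O_X$. After shrinking $\D$, it is flat, so Lemma \ref{l:spread} gives $\mathcal X\to\mathcal S$ over $K_0$. By Theorem \ref{t:hyper}, after a local alteration of $\mathcal S$ there is a semistable hypercover $\mathcal Y_\bullet$ of $\mathcal X$ of any desired length. The map $\D\to\mathcal S$ lifts to this local alteration after a non-constant map of pointed discs.

Replace $\mathcal S$ by the Zariski closure of the image of $\D$, and resolve, so that $\mathcal S$ is smooth and $\mathcal Y_\bullet$ is compatible with a strict normal crossings divisor. The disc lifts by the valuative criterion, and its image is not contained in the divisor. We restrict to a connected affinoid neighbourhood of the image of $0$.

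By Steps 1 and 2, the theorem holds for $\mathcal Y_\bullet$, with $n+1$ in place of $n$. So the pullback $Y'_\bullet$ of $\mathcal Y_\bullet$ to $\D$ satisfies \eqref{eq:tf}. After a further map of pointed discs, the hypercover $Y_\bullet\times_XY'_\bullet$ of $X'$ has a semistable refinement. Proposition \ref{p:finite}(2), applied twice, gives \eqref{eq:tf} for $Y_\bullet$.
\end{proof}

\section{The relative Hodge--Tate sequence}
Let $f\colon X\to S$ be any proper morphism of rigid spaces. Let $S'\to S$ be affinoid, and let $Y_\bullet$ be a semistable hypercover of $X_{S'}$ of length $N$. For adapted $T\to S'$, Proposition \ref{p:local} shows that the descent spectral sequence of $Y_{\bullet,T}$ has the form
\begin{equation}\label{eq:descent}
E_2^{ij}(T)=H^i(\uOm^j(Y_{\bullet,T}))(-j)\Rightarrow H^{i+j}_v(X_T,\O)\qquad(i<N).
\end{equation}
In each total degree, we only use hypercovers of length $N\gg0$.

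\begin{Theorem}\label{t:main}
\leavevmode
\begin{enumerate}
\item The sheaves associated to $T\mapsto H^i(\uOm^j(Y_{\bullet,T}))$ are canonically independent of $Y_\bullet$ and glue to an $\O$-module $R^if_*\uOm^j_{X|S}$ on $S_v$. The sequences \eqref{eq:descent} glue to a spectral sequence
\begin{equation}\label{eq:main}
E_2^{ij}=R^if_*\uOm^j_{X|S}(-j)\Rightarrow(R^{i+j}f_{v*}\Z_p)\hotimes\O.
\end{equation}
\item If $S$ is affinoid, $R^if_*\uOm^j_{X|S}$ is stratified after a local alteration. The value of \eqref{eq:main} at a geometric point $s$ is the sequence \eqref{eq:abs} of $X_s$. If all fibres have dimension $\le d$, then $E_2^{ij}=0$ unless $0\le i,j\le d$.
\item The sequence \eqref{eq:main} degenerates at $E_2$.
\item It is functorial for commutative squares of proper morphisms, allowing extensions of $K$. Cartesian squares induce isomorphisms.
\item If $f$ is smooth, then $R^if_*\uOm^j_{X|S}=\lambda^*R^if_*\Omega^j_{X|S}$, and \eqref{eq:main} restricts to a degenerate spectral sequence of vector bundles on $S_\proet$ with abutment $R^{i+j}f_{\proet*}\widehat\Z_p\otimes\widehat\O$.
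\end{enumerate}
\end{Theorem}

Let $\Fil_jH^n_v(X_T,\O)$ consist of the classes whose restriction to every geometric fibre lies in the $j$-th step of Guo's filtration. We call this the \emph{fibrewise filtration}.

\begin{Lemma}\label{l:criterion}
Let $E(T)\Rightarrow H^*_v(X_T,\O)$ be a first quadrant spectral sequence which is functorial in $T$. Suppose that in total degrees $\le n+1$, the $E_2$-terms are detected by points and the sequence agrees with \eqref{eq:abs} at geometric points. Then all differentials $d_r$ with $r\ge2$ leaving total degree $\le n$ vanish, and the induced filtration on $H^n_v(X_T,\O)$ is the fibrewise one.
\end{Lemma}
\begin{proof}
By induction on $r$, the terms of $E_r$ in total degree $\le n+1$ are subpresheaves of those of $E_2$. As $d_r$ vanishes at every point by Theorem \ref{t:guo}, it vanishes. Next, suppose that a class lies in the $k$-th step of the filtration, and at every point in the $(k-1)$-st. Then its image in $E_2^{n-k,k}$ vanishes at every point, so the class lies in the $(k-1)$-st step.
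\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}, parts (1)--(4)]
Fix $n$. We first work with an affinoid $S$ and a semistable hypercover $Y_\bullet$ of length $N\gg0$. Put $\mathcal H^{ij}(T)=H^i(\uOm^j(Y_{\bullet,T}))$ for adapted $T$.

\emph{Geometric points.} For a piecewise semistable affinoid $Y$ over $C$, the complex $\DB^j(Y)$ is concentrated in degree $0$. This is Lemma \ref{l:omega} for a point. So Guo's filtration on $R\Gamma_v(Y,\O)$ is the canonical one. By Proposition \ref{p:hdescent}, at a geometric point $s$ the sequence \eqref{eq:descent} therefore agrees with \eqref{eq:abs} for $X_s$ in total degrees $\le n+1$.

\emph{Stratification.} We claim that for $i+j\le n+1$, the presheaf $\mathcal H^{ij}$ is stratified after a local alteration of $S$. We use induction on $\dim S$. By resolution, we may assume that $S$ is smooth and connected, and that $Y_\bullet$ is compatible with a strict normal crossings divisor $D$. Lemma \ref{l:bc} and Theorem \ref{t:free} give an exact sequence
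\[\mathcal H^{i-1,j}(D_T)\to\mathcal E^{ij}\otimes_A\I_D(T)\to\mathcal H^{ij}(T)\to\mathcal H^{ij}(D_T)\to\mathcal E^{i+1,j}\otimes_A\I_D(T).\]
Since the $\mathcal E^{ij}$ are projective, the targets of the outer maps are detected by points outside $D$. Their sources vanish at such points. Hence we have a short exact sequence
\[0\to\mathcal E^{ij}\otimes_A\I_D(T)\to\mathcal H^{ij}(T)\to\mathcal H^{ij}(D_T)\to0.\]
By induction, $\mathcal H^{ij}$ is stratified over a local alteration $D'\to D$. By Lemma \ref{l:retract}, there is a local alteration $S'\to S$ such that $(D_{S'})_\red$ maps to $D'$. Pulling back the strata and vector bundles from $D'$ proves the claim.

\emph{Gluing.} Lemma \ref{l:criterion} now applies to adapted $T\to S'$. For $i+j=n$, it shows that the differentials vanish and gives isomorphisms
\begin{equation}\label{eq:gr}
\mathcal H^{ij}(T)(-j)=\Fil_jH^n_v(X_T,\O)/\Fil_{j-1}H^n_v(X_T,\O).
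\end{equation}
The right hand side does not involve $Y_\bullet$, and \eqref{eq:gr} is compatible with maps of hypercovers. So after sheafification, such maps induce isomorphisms on $\mathcal H^{ij}$ that do not depend on the choice of map. By Theorem \ref{t:hyper}, semistable hypercovers exist v-locally, and any two have a common refinement v-locally. Hence the sheaves and the spectral sequences glue. Proposition \ref{p:PCT} identifies the abutment.

This proves (1) and (3). Part (2) follows from the first two steps, since stratified presheaves are sheaves and are detected by points. For (4), we pull back a semistable hypercover. If the square is Cartesian, the result is semistable. Otherwise we refine it by Theorem \ref{t:hyper}.
\end{proof}

\begin{Corollary}
The Hodge--Tate filtrations of the fibres of $f$ glue to a filtration on $(R^nf_{v*}\Z_p)\hotimes\O$ with graded pieces $R^{n-j}f_*\uOm^j_{X|S}(-j)$. For $T$ in a basis of $S_v$ and any Zariski closed $T'\subseteq T$, the restriction map
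\[\Fil_jH^n_v(X_T,\O)\to\Fil_jH^n_v(X_{T'},\O)\]
is surjective.
\end{Corollary}
\begin{proof}
This follows from \eqref{eq:gr}. By Lemma \ref{l:extend}, restriction to $T'$ is surjective for every stratified presheaf.
\end{proof}

For part (5), we adapt Deligne's argument by lengths \cite[Th\'eor\`eme 5.5]{Del68}.

\begin{Theorem}\label{t:deligne}
Let $f\colon X\to S$ be a smooth proper morphism of rigid spaces over $K$. Then $R^if_*\Omega^j_{X|S}$ is finite locally free and commutes with base change to rigid and perfectoid spaces. The relative Hodge--de Rham spectral sequence degenerates at $E_1$.
\end{Theorem}
\begin{proof}
Let $s$ be a classical point with residue field $k$, and put $h^{ij}=\dim_kH^i(X_s,\Omega^j)$. By \cite[Proposition 3.2]{Heu}, near $s$ the complex $Rf_*\Omega^j_{X|S}$ is represented, compatibly with these base changes, by a bounded complex $P_j$ of finite free modules. We choose it minimal at $s$, so that $P_j^i$ has rank $h^{ij}$.

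Consider the finite $k$-algebra $R=\O_{S,s}/\mathfrak m_s^q$. Complete $X_R\times_kX_s$ along the diagonal copy of $X_s$. In local \'etale coordinates, the completion is a formal polydisc both over $X_R$ and over $X_s\otimes_kR$. The formal Poincar\'e lemma thus gives $H^n_\dR(X_R|R)\cong H^n_\dR(X_s)\otimes_kR$. The Hodge--de Rham sequence of $X_s$ degenerates by \cite[Theorem 13.3]{BMS}. Hence
\[\dim_kR\cdot\sum_{i+j=n}h^{ij}=\dim_kH^n_\dR(X_R|R)\le\sum_{i+j=n}\dim_kH^i(P_j\otimes R)\le\dim_kR\cdot\sum_{i+j=n}h^{ij}.\]
So equality holds throughout. Thus the differentials of $P_j\otimes R$ vanish, and so do those of the Hodge--de Rham sequence of $X_R$. As $q$ and $s$ are arbitrary, Krull's intersection theorem gives all claims.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}, part (5)]
Locally on $S$, choose a hypercover by disjoint unions of open subspaces with toric charts. Then $\uOm^j=\Omega^j$, and \eqref{eq:descent} is the Leray sequence of $X_{T,v}\to X_{T,\an}$ used in \cite{Heu}. Theorem \ref{t:deligne} identifies its $E_2$-terms with $\lambda^*R^if_*\Omega^j_{X|S}(-j)$. All terms are now v-vector bundles, so they are acyclic on affinoid perfectoid spaces. We may therefore restrict to $S_\proet$, where \cite[Theorem 4.4]{Heu} identifies the abutment.
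\end{proof}

\section{The case of nodal curve fibrations}\label{s:curves}
Let $S$ be smooth, and let $f\colon X\to S$ be a proper relative curve with connected geometric fibres which is covered by open charts. Its fibres are nodal, and $\Omega^1_{\log}$ is the dualising sheaf $\omega_{X|S}$. We use a hypercover by open charts. The cohomology groups of $\O_X$ and $\omega_{X|S}$ on the fibres have constant dimension. So they commute with base change to adapted $T$, by the arguments for Lemma \ref{l:bc} and Corollary \ref{c:perfect}. In degree one, Theorem \ref{t:main} is therefore an exact sequence
\[0\to\lambda^*R^1f_*\O_X\to(R^1f_{v*}\Z_p)\hotimes\O\to f_*\uOm^1_{X|S}(-1)\to0.\]
Here $f_*\uOm^1_{X|S}\subseteq\lambda^*f_*\omega_{X|S}$ consists of the sections whose residue vanishes at every node of every geometric fibre.

For instance, let $S$ be a disc, and suppose that the fibres have genus one and are smooth except for a polygon over $0$. A local generator of $f_*\omega_{X|S}$ has non-zero residues on the polygon. Hence
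\[f_*\uOm^1_{X|S}=\I_{\{0\}}\otimes\lambda^*f_*\omega_{X|S}.\]
The fibres of this sheaf have dimension one away from the origin, and dimension zero at the origin. By Nakayama's lemma, no coherent sheaf on $S$ has these fibres. So the $E_2$-terms of a relative Hodge--Tate sequence that recovers \eqref{eq:abs} on all fibres cannot in general come from coherent sheaves.

\end{document}
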